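\documentclass[12pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\PPP}{\mathscr{P}}
\newcommand{\RRR}{\mathscr{R}}
\newcommand{\XXX}{\mathscr{X}}
\newcommand{\mumu}{\boldsymbol{\mu}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\SB}{\operatorname{SB}}
\newcommand{\Vol}{\operatorname{Vol}}

\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
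\theoremstyle{definition}
\newtheorem{setup}[subsection]{Set-up}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}
\newtheorem{remark}[subsection]{Remark}

\renewcommand{\theenumi}{\rm (\roman{enumi})}
\renewcommand{\labelenumi}{\rm (\roman{enumi})}

\begin{document}
\title[Derived equivalent unirational threefolds]{On the stable birational
geometry of derived equivalent unirational threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the derived category of a smooth projective unirational threefold
does not determine its stable birational type. In fact, the Fourier--Mukai
partners of such a threefold can have arbitrarily many stable birational types.
\end{abstract}

\maketitle

\section{Introduction}

We compare two equivalence relations on smooth complex projective varieties.
Two such varieties $X$ and $X'$ are \emph{derived equivalent} if their bounded
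derived categories of coherent sheaves are equivalent as $\CC$-linear
triangulated categories. They are \emph{stably birational} if $X\times\PP^N$ is
birational to $X'\times\PP^{N'}$ for some $N$ and $N'$. A basic link between the
two relations is due to Y.~Kawamata.

\begin{theorem}[{\cite{Kawamata}}]
If $X$ and $X'$ are derived equivalent and one of the divisors $K_X$, $-K_X$ is
big, then $X$ and $X'$ are birational.
\end{theorem}

This applies to Fano varieties. Without the bigness assumption the conclusion
fails, for example for abelian varieties \cite{Mukai}, Calabi--Yau threefolds
\cite{BC}, and minimal threefolds of Kodaira dimension one \cite{Uehara2}; see
\cite{LO} for a general discussion. These varieties are not uniruled, and for
non-uniruled varieties stable birationality is the same as birationality. On the
other hand, the derived equivalent elliptic surfaces of \cite{Uehara1} and the
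derived equivalent threefolds of \cite{Lesieutre} are all rational. These results
leave the following question open.

\begin{question}
\label{question}
Are derived equivalent rationally connected varieties stably birational?
\end{question}

The answer is positive in dimension at most two, where rationally connected
varieties are rational. The question belongs to the program of relating derived
categories to stable rationality and zero-cycles, surveyed in \cite{AB}. In this
direction, stably irrational varieties with full exceptional collections were
found recently \cite{exc}. We know of no published answer to
Question~\ref{question}.

We answer it in the negative in the first possible dimension. Fix an odd integer
$m\ge 5$, a complex elliptic curve $E$ with points $\tau$ and $\varepsilon$ of
orders $m$ and $2$, and a complex number $a\neq 0,\pm\frac12$. In
Section~\ref{sec:X} we attach to these data smooth projective threefolds $X_k$,
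where $k\in(\ZZ/m)^*$. They are crepant resolutions of quotients of the product
of $E$ and a rational surface by a dihedral group of order $4m$.

\begin{theorem}
\label{thm:main}
The threefolds $X_k$ have the following properties.
\begin{enumerate}
\item\label{main1}
They are unirational and belong to one smooth projective family with connected
base.
\item\label{main2}
They are pairwise derived equivalent.
\item\label{main3}
Assume that $j(E)$ and $a$ are algebraically independent over $\QQ$. Then $X_k$
and $X_l$ are stably birational if and only if $k\equiv\pm l \bmod m$.
\end{enumerate}
\end{theorem}

For $m=5$ we get two stable birational types. Taking a large prime $m$ and
multiplying by a projective space, we obtain:

\begin{corollary}
For any $n\ge 3$ and $r\ge 2$ there exist $r$ smooth complex projective
unirational varieties of dimension $n$ that are pairwise derived equivalent and
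deformation equivalent, and no two of which are stably birational.
\end{corollary}

By \cite{LL} the classes of these varieties in the Grothendieck ring are distinct
even modulo the class of the affine line. In contrast, the threefolds $X_k$ have
isomorphic Chow groups of zero-cycles over every extension of $\CC$
(Proposition~\ref{prop:CH}).

The equivalences come from the relative Fourier--Mukai transforms of Bridgeland
and Maciocia \cite{BM}. The idea of producing many partners from a fiber of large
multiplicity is Uehara's \cite{Uehara1}, \cite{Uehara2}. The main point of the
paper is~\ref{main3}. We use the motivic volume of Nicaise and Shinder \cite{NS},
which was applied to separate stable birational types in \cite{Shinder2}, and the
specialization theorem of Kontsevich and Tschinkel \cite{KT}. They reduce the
problem to conic bundle surfaces over a rational function field, obtained by
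twisting an involution that fixes a hyperelliptic curve $C$. Bogomolov and
Prokhorov \cite{BP} showed that the genus of $C$ is a stable invariant of such an
involution; see also \cite{Shinder1}. We prove that any stable birational
self-map of the twisted surface acts on its Brauer group through an
\emph{automorphism} of $C$ (Proposition~\ref{prop:aut}). This is enough to
recover~$\pm k$.

\section{Preliminaries}

\subsection{Notation}
All fields have characteristic zero and contain $\overline{\QQ}\subset\CC$.
Throughout the paper:
\begin{itemize}
\item
$m\ge 5$ is odd, $\zeta:=e^{2\pi i/m}$, and $k$, $l$ are integers coprime to $m$;
\item
$\mumu_n$ is the set of $n$-th roots of unity;
\item
$G:=\langle \rho,\sigma \mid \rho^m=\sigma^2=1,\ \sigma\rho\sigma=\rho^{-1}\rangle
\times\langle\iota\mid \iota^2=1\rangle$;
\item
$H:=\langle\rho,\iota\rangle\subset G$, a cyclic subgroup of order $2m$ and
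index $2$;
\item
$\ZZ[\SB_K]$ is the free abelian group on the stable birational classes $[X]$ of
varieties over a field $K$.
\end{itemize}

\subsection{Elliptic threefolds}
By a \emph{minimal elliptic threefold} we mean a flat morphism $f:X\to\Sigma$
from a smooth complex projective threefold to a smooth projective surface such
that a general fiber is a curve of genus one and $K_X\cdot\Gamma=0$ for every
curve $\Gamma$ contracted by $f$. We do not require a section. The generic fiber
is denoted by $X_\eta$.

\begin{theorem}[{\cite[Theorem~1.2, \S 2.1, \S 8]{BM}}, see also \cite{BI}]
\label{thm:BM}
Let $X\to\Sigma$ be a minimal elliptic threefold, let $L$ be an ample divisor on
$X$, and let $d$ be an integer coprime to $\deg L|_{X_\eta}$. Then there is a
minimal elliptic threefold $X'\to\Sigma$ such that
$X'_\eta\simeq\Pic^d(X_\eta)$ and $\Db(X')\simeq\Db(X)$.
\end{theorem}

Here $X'$ is the component of the relative moduli space of $L$-stable sheaves
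that contains the line bundles of degree $d$ on smooth fibers. It is fine by the
coprimality assumption. The equidimensionality hypothesis of
\cite[Theorem~1.2]{BM} is shown in that paper to be automatic for threefolds.

\begin{theorem}[{\cite[Theorem~4.6]{Kawamata}, \cite{Bridgeland}}]
\label{thm:flop}
Two minimal elliptic threefolds over $\Sigma$ with isomorphic generic fibers are
derived equivalent.
\end{theorem}

Indeed, they are birational over $\Sigma$ and both canonical classes are nef over
$\Sigma$, so they are $K$-equivalent by the negativity lemma. By the cited
results, $K$-equivalent smooth projective threefolds are connected by flops, and
these flops induce derived equivalences.

\subsection{Specialization}
We need two results on stable birational types in families.

\begin{theorem}[{\cite{NS}, \cite[\S 3]{NO}}]
\label{thm:vol}
Let $\kk$ be an algebraically closed field and let
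$\Omega:=\bigcup_n\kk(\!(t^{1/n})\!)$. There is a homomorphism
$\Vol:\ZZ[\SB_\Omega]\to\ZZ[\SB_\kk]$ with the following property. Let $\XXX$ be
a regular flat projective $\kk[[t]]$-scheme whose special fiber is a reduced
union of two smooth varieties $V$ and $W$ meeting transversally along an
irreducible variety. Then
\[
\Vol[\XXX_\Omega]=[V]+[W]-[V\cap W].
\]
\end{theorem}

\begin{theorem}[{\cite[\S 3]{KT}}]
\label{thm:KT}
Consider two smooth projective schemes with geometrically connected fibers over a
discrete valuation ring of residue characteristic zero. If the generic fibers are
stably birational over the fraction field, then the special fibers are stably
birational over the residue field.
\end{theorem}

In \cite{KT} this is proved for complete rings and birational equivalence. To get
the form above, complete the ring and multiply by projective spaces.

\section{Conic bundle surfaces}
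\label{sec:Z}

\begin{setup}
\label{setup:Q}
Let $Q$ be the blowup of the quadric
\[
\{u^2-v^2=w_0^2-w_1^2\}\subset\PP^3
\]
at the two points $(1:\pm1:0:0)$. The function $\lambda:=w_1/w_0$ defines a conic
bundle $Q\to\PP^1_\lambda$, and the two exceptional curves are sections. For
$\lambda\neq\infty$ the fiber is
\[
Q_\lambda=\{u^2-v^2=(1-\lambda^2)w^2\}\subset\PP^2,\qquad w:=w_0.
\]
The only singular fibers lie over $\lambda=\pm1$. The group $G$ acts on $Q$ over
$\PP^1_\lambda$: the element $\rho$ acts trivially, $\sigma$ changes the signs of
$w_0$ and $w_1$, and $\iota$ changes the sign of $v$. The fixed locus of $\iota$
is the curve $\{v=0\}$, a double cover of $\PP^1_\lambda$ branched over $\pm1$.

Over $\CC$, put
\[
Z:=\PP^1_z\times_{\PP^1_\lambda}Q,\qquad \lambda=z^m.
\]
This is a smooth rational surface. The group $H$ acts on it, $\rho$ by
$z\mapsto\zeta z$ and $\iota$ through $Q$. The fixed locus of $\iota$ is the
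smooth hyperelliptic curve
\[
C=\{v=0\}\subset Z
\]
of genus $m-1$. The double cover $C\to\PP^1_z$ is branched over $\mumu_{2m}$.

Let $H$ act on the affine line with coordinate $x$ by $\rho:x\mapsto\zeta^kx$ and
$\iota:x\mapsto-x$. Then
\begin{equation}
\label{eq:Zk}
Z_k:=(\Spec\CC(x)\times Z)/H
\end{equation}
is a smooth projective surface over $\CC(x^{2m})$.
\end{setup}

\begin{theorem}
\label{thm:Z}
If $Z_k$ and $Z_l$ are stably birational over $\CC(x^{2m})$, then
$k\equiv\pm l\bmod m$.
\end{theorem}

Put $y:=x^2$ and $F:=\CC(y)$. Over $F$ all the surfaces $Z_k$ become isomorphic
to
\[
Y:=(\Spec\CC(x)\times Z)/\langle\iota\rangle.
\]
In terms of the invariant coordinate $v':=v/x$, this is the conic bundle
\[
u^2-y\,v'^2=(1-z^{2m})\,w^2
\]
over $\PP^1_F$. For a subset $I\subset\mumu_{2m}$ of even cardinality put
$f_I:=\prod_{e\in I}(z-e)$, and denote by $I^c$ the complement of $I$. Let $B$ be
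the group of even subsets of $\mumu_{2m}$ under symmetric difference, modulo
$I\sim I^c$.

\begin{lemma}
\label{lem:Br}
There are isomorphisms $B\simeq\Br(Y)$ and $B\simeq H^1(C,\ZZ/2)$. The first
sends $I$ to the quaternion class $\beta_I:=(y,f_I)$. The second sends $I$ to the
class $\eta_I$ of the double cover given by $\sqrt{f_I}$.
\end{lemma}

\begin{proof}
The second isomorphism is the classical description of the \'etale double covers
of a hyperelliptic curve. For the first we use the standard description of the
Brauer group of a conic bundle over $\PP^1$ (see \cite[\S 11.3]{CTS}). The generic
fiber of $Y\to\PP^1_F$ has class $(y,1-z^{2m})$. Its residue is the nontrivial
element $y\in F^*/F^{*2}$ at each point of $\mumu_{2m}$, and is trivial elsewhere.
Hence $\Br(Y)$ consists of the pull-backs of those classes in $\Br(F(z))$ that
are unramified outside $\mumu_{2m}$ and have residue $1$ or $y$ at each point of
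$\mumu_{2m}$. The kernel of the pull-back is generated by $(y,1-z^{2m})$. We have
$\Br(F)=0$ by Tsen's theorem. So by Faddeev's exact sequence the classes in
question are exactly the $(y,f_I)$ with $\#I$ even.
\end{proof}

From now on we identify $\Br(Y)$ with $H^1(C,\ZZ/2)$ by
$\beta_I\mapsto\eta_I$.

Put $M:=\CC(C)$ and $L:=M(\!(y)\!)\supset F$. A point $P\in Y(L)$ is the same as
an $\iota$-equivariant $\CC$-morphism $\Spec M(\!(x)\!)\to Z$, where $\iota$ acts
trivially on $M$. Since $Z$ is proper, this morphism extends to $\Spec M[[x]]$.
The involution acts trivially on the closed point $\Spec M$, so this point is
mapped to the fixed locus. We obtain a point $\bar P\in C(M)$, that is, a
possibly constant morphism $\bar P:C\to C$. Let
$\partial:\Br(L)[2]\to M^*/M^{*2}$ be the residue map, and recall that
$H^1(C,\ZZ/2)$ is a subgroup of $M^*/M^{*2}$.

\begin{lemma}
\label{lem:res}
For any $P\in Y(L)$ we have $\partial(\beta_I(P))=\bar P^*\eta_I$.
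\end{lemma}

\begin{proof}
One of the three functions $f_I$, $f_{I^c}$, $f_I/z^{\#I}$ is regular and nonzero
at the point $z(\bar P)\in\PP^1(M)$. Call it $f$. Then $\beta_I=(y,f)$, and
$\eta_I$ is the class of $f$. The point $z(P)\in\PP^1(L)$ specializes to
$z(\bar P)$. Hence $f(z(P))$ is a unit of $M[[y]]$ with reduction $f(z(\bar P))$.
So the residue of $\beta_I(P)=(y,f(z(P)))$ is the class of $f(z(\bar P))$, which
is $\bar P^*\eta_I$.
\end{proof}

The Brauer group is a stable birational invariant of smooth projective
$F$-varieties. Thus a birational self-map of $Y\times\PP^N$ over $F$ induces an
automorphism of $\Br(Y)$. To compute it we follow a fixed point through the map,
in the spirit of the argument of Koll\'ar and Szab\'o \cite[Appendix]{RY}.

\begin{proposition}
\label{prop:aut}
Let $\Psi$ be a birational self-map of $Y\times\PP^N$ over $F$. Then there is an
automorphism $h$ of $C$ such that $\Psi^*=h^*$ on $\Br(Y)=H^1(C,\ZZ/2)$.
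\end{proposition}

\begin{proof}
Resolve the indeterminacy of $\Psi$ by a sequence of blowups
$\tilde Y\to Y\times\PP^N$ with smooth centers defined over $F$. Let
$p_0,\,p_1:\tilde Y\to Y$ be the projections to the factor $Y$ of the source and
of the target of $\Psi$. Then $p_0^*\Psi^*\beta=p_1^*\beta$ for all
$\beta\in\Br(Y)$.

Let $P_0\in Y(L)$ be given by the composition
$\Spec M(\!(x)\!)\to\Spec M\to C\subset Z$, so that $\bar P_0$ is the identity of
$C$. The fiber of a blowup with smooth center over an $L$-point is a projective
space over $L$. Therefore $P_0=p_0(\tilde P)$ for some $\tilde P\in\tilde Y(L)$.
Put $P_1:=p_1(\tilde P)$ and $h:=\bar P_1$. We have
$(\Psi^*\beta)(P_0)=\beta(P_1)$. Taking residues and applying
Lemma~\ref{lem:res} to both sides, we get $\Psi^*=h^*$.

Since $\Psi^*$ is bijective and $B\neq0$, the morphism $h:C\to C$ is not
constant. The genus of $C$ is at least two, so $h$ is an automorphism.
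\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
For $b\in\ZZ/m$, let $\psi_b$ be the automorphism of the scheme $Y$ induced by
$x\mapsto\zeta x$ and by the automorphism $\rho^b$ of $Z$. Let $k'$ and $l'$ be
the inverses of $k$ and $l$ modulo $m$. The generator $y\mapsto\zeta^2y$ of the
Galois group of $F/\CC(x^{2m})$ acts on $Z_k\otimes F=Y$ as $\psi_{k'}$, and on
$Z_l\otimes F=Y$ as $\psi_{l'}$. So a stable birational equivalence between $Z_k$
and $Z_l$ gives a birational self-map $\Psi$ of $Y\times\PP^N$ over $F$ such that
\[
\Psi\circ\psi_{k'}=\psi_{l'}\circ\Psi.
\]
Nonzero complex numbers are squares, so $\psi_b^*\beta_I=\beta_{\zeta^{-b}I}$. In
other words, $\psi_b^*=(\rho^b)^*$ on $H^1(C,\ZZ/2)$. With $h$ as in
Proposition~\ref{prop:aut}, we obtain
\[
(h\circ\rho^{k'})^*=(\rho^{l'}\circ h)^*\qquad\text{on } H^1(C,\ZZ/2).
\]

The automorphism $h$ descends to an automorphism $\bar h$ of $\PP^1_z$ that
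preserves $\mumu_{2m}$, and $h^*\eta_I=\eta_{\bar h^{-1}(I)}$. Thus
$\bar h\rho^{k'}$ and $\rho^{l'}\bar h$ act in the same way on $B$. Since $2m>4$,
distinct two-element subsets of $\mumu_{2m}$ have distinct classes in $B$. Hence
$\bar h\rho^{k'}$ and $\rho^{l'}\bar h$ agree on all two-element subsets, and so
on all points of $\mumu_{2m}$. It follows that they agree on $\PP^1_z$.
Therefore the rotations $z\mapsto\zeta^{k'}z$ and $z\mapsto\zeta^{l'}z$ are
conjugate in $\mathrm{PGL}_2(\CC)$. This means that $k'\equiv\pm l'\bmod m$.
\end{proof}

\section{Threefolds $X_k$}
\label{sec:X}

\begin{setup}
\label{setup:X}
Over an algebraically closed field, fix an elliptic curve $E$, points
$\tau,\,\varepsilon\in E$ of orders $m$ and $2$, and a constant
$a\neq0,\pm\frac12$. Let $G$ act on $\PP^1_s$ by
\[
\rho(s)=\zeta s,\qquad \sigma(s)=s^{-1},\qquad \iota(s)=s.
\]
The morphism $\PP^1_s\to\PP^1_\lambda$ given by $\lambda=a(s^m+s^{-m})$ is
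$G$-invariant. It is branched only over $\pm2a$ and $\infty$, where the fibers of
$Q$ are smooth. Hence
\[
R:=\PP^1_s\times_{\PP^1_\lambda}Q
\]
is a smooth rational surface. The diagonal action of $G$ on $R$ is faithful.
\end{setup}

\begin{lemma}
\label{lem:R}
\begin{enumerate}
\item\label{R1}
Each $g\in G\setminus H$ is an involution with exactly four fixed points on $R$.
None of these points is fixed by a nontrivial element of $H$.
\item\label{R2}
Let $\hat R\to R$ be the blowup of all these points. Then the fixed locus of
$g\in G\setminus H$ on $\hat R$ consists of four exceptional curves, and the
surface $\Sigma:=\hat R/G$ is smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{R1} The involution $g$ has two fixed points on $\PP^1_s$, and they satisfy
$s^{2m}=1$. The fibers of $R$ over them are smooth conics $Q_{\pm2a}$, on which
$g$ acts as $\sigma$ or as $\sigma\iota$. On each conic there are two fixed
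points, given by $w=0$ in the first case and by $u=0$ in the second. At these
points $s\neq0,\infty$ and $v\neq0$, so their stabilizers in $H$ are trivial.

\ref{R2} The involution $g$ acts as $-1$ on the tangent space at an isolated
fixed point. So it fixes the corresponding exceptional curve pointwise, and it is
a reflection there. By~\ref{R1}, the stabilizer of any point of this curve is
$\langle g\rangle$. The stabilizer of a point outside the exceptional curves lies
in $H$. It contains $\rho$ if $s\in\{0,\infty\}$, and it meets
$\langle\rho\rangle$ trivially otherwise. So it is generated by a subset of
$\{\rho,\iota\}$. The fixed loci of $\rho$ and $\iota$ are curves, namely the
fibers over $s=0,\infty$ and the curve $\{v=0\}$. Thus all stabilizers are
generated by complex reflections, and $\Sigma$ is smooth.
\end{proof}

Define the \emph{$k$-th action} of $G$ on $E$ by
\begin{equation}
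\label{eq:action}
\rho(e)=e+k\tau,\qquad \sigma(e)=-e,\qquad \iota(e)=e+\varepsilon,
\end{equation}
and let $G$ act diagonally on $E\times\hat R$. The subgroup $H$ acts freely, so
all stabilizers have order at most two. An element of $G\setminus H$ has four
fixed points on $E$, so its fixed locus on $E\times\hat R$ is a union of smooth
curves. All these curves are pairwise disjoint.

\begin{definition}
\label{def:X}
Blow up $E\times\hat R$ along the fixed curves of all elements of $G\setminus H$.
The quotient of the blowup by $G$ is denoted by $X_k$.
\end{definition}

On the blowup, the nontrivial stabilizers are generated by reflections. Hence
$X_k$ is a smooth projective threefold. The quotient $(E\times\hat R)/G$ has
transversal singularities of type $\mathrm A_1$ along disjoint smooth curves, and
$X_k$ is its crepant resolution. The automorphism $-1$ of $E$ induces an
isomorphism
\begin{equation}
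\label{eq:sign}
X_k\simeq X_{-k}.
\end{equation}
In the rest of this section the ground field is $\CC$.

\begin{proposition}
\label{prop:unirat}
Each $X_k$ admits a dominant rational map $\PP^3\dashrightarrow X_k$ of degree
two. All the $X_k$ are fibers of one smooth projective family with connected
base.
\end{proposition}

\begin{proof}
Let $D:=\langle\rho,\sigma\rangle$, a subgroup of index two in $G$. It acts
faithfully on $E$, and $E/D\simeq\PP^1$. So the generic fibers of both morphisms
\[
(E\times R)/D\longrightarrow(E\times\PP^1_s)/D\longrightarrow E/D
\]
are smooth conics. By Tsen's theorem the surface in the middle is rational. The
exceptional curve of $Q$ over $(1:1:0:0)$ is a $D$-invariant section of
$Q\to\PP^1_\lambda$, and it induces a section of the first morphism. Hence
$(E\times R)/D$ is rational. It is a double cover of $(E\times R)/G$, which is
birational to $X_k$.

To give $(\tau,\varepsilon)$ is the same as to give the point $\tau+\varepsilon$
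of order $2m$. Thus the data of~\ref{setup:X} are parametrized by the smooth
irreducible surface
\begin{equation}
\label{eq:T}
T:=Y_1(2m)\times\left(\mathbb A^1\setminus\{0,\pm\tfrac12\}\right),
\end{equation}
where the modular curve $Y_1(2m)$ is a fine moduli space. Carry out the
construction of $X_1$ over $T$. The centers of both blowups are disjoint unions
of fixed loci of involutions, so they are smooth over $T$. The final quotient is
smooth over $T$ because the stabilizers are generated by reflections. The fiber
of the resulting family over $(E,k\tau,\varepsilon,a)$ is $X_k$.
\end{proof}

\begin{proposition}
\label{prop:D}
We have $\Db(X_k)\simeq\Db(X_1)$.
\end{proposition}

\begin{proof}
The projection to $\hat R$ induces a morphism $f_k:X_k\to\Sigma$ with general
fiber $E$. Each curve $E\times\{r\}$ meets the center of the blowup in finitely
many points, so all fibers of $f_k$ are one-dimensional. As $X_k$ and $\Sigma$
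are smooth, $f_k$ is flat. The quotient map $E\times\hat R\to(E\times\hat R)/G$
is \'etale in codimension one, the resolution $X_k$ is crepant, and
$K_{E\times\hat R}$ is pulled back from $\hat R$. Therefore $K_{X_k}$ has degree
zero on all curves contracted by $f_k$. Thus $f_k$ is a minimal elliptic
threefold. Its generic fiber is
\[
(X_k)_\eta=(E\times\Spec\CC(R))/G,
\]
where $G$ acts on $E$ by the $k$-th action.

Since $m$ is odd and $X_k$ depends only on $k\bmod m$, we may assume that $k$ is
positive and odd. Let $G$ act on $\Pic^k(E)$ through the first action on $E$, and
identify $\Pic^k(E)$ with $E$ by taking the sum of the points of a divisor. Then
$\rho$ acts as the translation by $k\tau$, the element $\iota$ acts as the
translation by $k\varepsilon=\varepsilon$, and $\sigma$ acts as $-1$. This is the
$k$-th action. By Galois descent,
\[
\Pic^k((X_1)_\eta)\simeq(X_k)_\eta\qquad\text{over } \CC(\Sigma).
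\]

The $G$-orbit of $0\in E$ has $2m$ points. It gives a divisor $L_0$ on $X_1$ of
degree $2m$ on $(X_1)_\eta$. Let $L_1$ be an ample divisor on $X_1$. For $n\gg0$
the divisor $L_0+nkL_1$ is ample. Its degree on $(X_1)_\eta$ is congruent to $2m$
modulo $k$, hence coprime to $k$. By Theorem~\ref{thm:BM}, the threefold $X_1$ is
derived equivalent to a minimal elliptic threefold over $\Sigma$ with generic
fiber $(X_k)_\eta$. By Theorem~\ref{thm:flop}, the latter is derived equivalent
to $X_k$.
\end{proof}

\section{Stable birational types}

We first separate the threefolds $X_k$ for one choice of the data. Put
\[
\kk:=\bigcup_n\CC(\!(q^{1/n})\!),\qquad
\Omega:=\bigcup_n\kk(\!(t^{1/n})\!).
\]
Let $E$ be the Tate curve $\mathbb G_{\mathrm m}/q^{\ZZ}$ over $\kk$, and let
$\tau,\,\varepsilon\in E$ be the images of $\zeta$ and $-1$.

\begin{theorem}
\label{thm:Omega}
Let $X_k$ be the threefolds over $\Omega$ attached to $(E,\tau,\varepsilon)$ and
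$a:=t^m$. If $X_k$ and $X_l$ are stably birational, then $k\equiv\pm l\bmod m$.
\end{theorem}

Let $Z$ be the surface of~\ref{setup:Q}. Over $\kk$, put
\[
W_k:=(E\times Z)/H,\qquad A:=E/\langle\tau,\varepsilon\rangle,
\]
where $H$ acts on $E$ by~\eqref{eq:action}. The elliptic curve $A$ does not
depend on $k$. The projection $W_k\to A$ is smooth, and its fibers are isomorphic
to $Z$.

\begin{lemma}
\label{lem:vol}
We have $\Vol[X_k]=[V_k]+[W_k]-[A]$, where $V_k$ is a smooth projective threefold
with $H^0(V_k,\Omega^1_{V_k})=0$.
\end{lemma}

\begin{proof}
Put $O:=\kk[[t]]$. Let $\PPP$ be the blowup of $\PP^1_s\times\Spec O$ at the
points $s=0$ and $s=\infty$ of the special fiber. The special fiber of $\PPP$ is
a reduced chain of three lines $\Gamma_-\cup\Gamma_0\cup\Gamma_+$, where
$\Gamma_+$ lies over $s=\infty$. The functions
\[
z_+:=ts,\qquad z_-:=t/s
\]
define morphisms $\PPP\to\PP^1$. The function $z_\pm$ is a coordinate on
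$\Gamma_\pm$, and it vanishes on the other two lines. The polar divisors of $z_+$
and $z_-$ are the disjoint sections $s=\infty$ and $s=0$. Hence
\[
\lambda=t^m(s^m+s^{-m})=z_+^m+z_-^m
\]
defines a $G$-invariant morphism $\PPP\to\PP^1_\lambda\times\Spec O$. It is
\'etale over $\lambda=\pm1$, as one sees on the special fiber.

Put $\RRR:=\PPP\times_{\PP^1_\lambda}Q$. This scheme is smooth over $\PPP$ where
$\lambda\neq\pm1$, and it is \'etale over $Q\times\Spec O$ near $\lambda=\pm1$.
So $\RRR$ is regular. Its generic fiber is $R$, and its special fiber is a
reduced chain of smooth surfaces $R_-\cup R_0\cup R_+$ meeting transversally.
Here $R_0=\Gamma_0\times Q_0$ and $R_0\cap R_+\simeq Q_0$. The coordinate $z=z_+$
identifies $R_+$ with $Z$, compatibly with the action of $H$.

An element $g\in G\setminus H$ interchanges the disjoint surfaces $R_+$ and
$R_-$. So its fixed locus on $\RRR$ does not meet $R_+\cup R_-$. This fixed locus
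is therefore contained in the part of $\RRR$ that is smooth over $O$, and it is
itself smooth and proper over $O$. As in Lemma~\ref{lem:R}\ref{R1}, the element
$g$ has four fixed points on $R_0$, and their stabilizers in $H$ are trivial.
Thus the fixed locus of $g$ consists of four sections, and the sections for
different $g$ are disjoint. Let $\hat\RRR$ be the blowup of all these sections.

Now repeat Definition~\ref{def:X} over $O$: blow up the fixed loci of the
elements of $G\setminus H$ on $E\times\hat\RRR$, and divide by $G$. We get a flat
projective $O$-scheme $\XXX_k$ with $(\XXX_k)_\Omega\simeq X_k$. Near
$E\times(R_+\cup R_-)$ nothing is blown up and $G$ acts freely. Elsewhere the
ambient scheme and the centers are smooth over $O$, and after the blowup the
stabilizers are generated by reflections. Hence $\XXX_k$ is regular, and its
special fiber is a reduced transversal union of two smooth threefolds. One of
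them is
\[
(E\times(R_+\sqcup R_-))/G=(E\times Z)/H=W_k.
\]
The other, which we call $V_k$, is birational to $(E\times R_0)/G$. The regular
$1$-forms on $E\times R_0$ come from $E$, and $\sigma$ acts on them by $-1$. So
$H^0(V_k,\Omega^1_{V_k})=0$. Finally, $V_k\cap W_k=(E\times Q_0)/H$ is a ruled
surface over $A$. The formula follows from Theorem~\ref{thm:vol}.
\end{proof}

\begin{lemma}
\label{lem:W}
If $W_k$ and $W_l$ are stably birational over $\kk$, then $k\equiv\pm l\bmod m$.
\end{lemma}

\begin{proof}
The fibers of $W_k$ and $W_l$ over the elliptic curve $A$ are rational. So a
birational map $W_k\times\PP^N\dashrightarrow W_l\times\PP^N$ covers an
automorphism $\gamma$ of the curve $A$. This curve is again a Tate curve, so
$j(A)\neq0,\,1728$. Hence $\gamma$ lifts to an automorphism of $E$ of the form
$e\mapsto\delta e+e_0$ with $\delta=\pm1$. The product of this lift with the
identity of $Z$ induces an isomorphism $W_{\delta l}\to W_l$ covering $\gamma$.
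Replacing $l$ by $\delta l$, we may assume that $\gamma$ is the identity. Then
the generic fibers of $W_k\to A$ and $W_l\to A$ are stably birational over
$\kk(A)$.

These varieties and the birational map are defined over
$K:=\CC(\!(q^{1/n})\!)$ for some $n$. Consider the identity component of the
N\'eron model of $E$ over $\CC[[q^{1/n}]]$. Its special fiber is
$\mathbb G_{\mathrm m}$, with coordinate $x$. The points $\tau$ and $\varepsilon$
extend to sections that specialize to $\zeta$ and $-1$. Let $\OOO\subset K(E)$ be
the local ring at the generic point of the special fiber. It is a discrete
valuation ring with residue field $\CC(x)$.

The $k$-th action of $H$ preserves $\OOO$. On the special fiber it is given by
$\rho:x\mapsto\zeta^kx$ and $\iota:x\mapsto-x$, so it is faithful there. Hence
$\Spec\OOO\to\Spec\OOO^H$ is an \'etale Galois cover. The discrete valuation ring
$\OOO^H$ does not depend on $k$. Its fraction field is $K(A)$ and its residue
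field is $\CC(x^{2m})$. The scheme
\[
(\Spec\OOO\times_\CC Z)/H
\]
is smooth and projective over $\OOO^H$. Its generic fiber is the generic fiber of
$W_k\to A$, and its special fiber is the surface $Z_k$ of~\eqref{eq:Zk}. The same
holds for $l$. By Theorem~\ref{thm:KT}, the surfaces $Z_k$ and $Z_l$ are stably
birational over $\CC(x^{2m})$. Now apply Theorem~\ref{thm:Z}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Omega}]
If $[X_k]=[X_l]$, then by Lemma~\ref{lem:vol}
\[
[V_k]+[W_k]=[V_l]+[W_l]
\]
in the free abelian group $\ZZ[\SB_\kk]$. The threefold $W_k$ has a nonzero
regular $1$-form and $V_l$ has none, so $[W_k]\neq[V_l]$. Therefore
$[W_k]=[W_l]$, and Lemma~\ref{lem:W} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assertions~\ref{main1} and~\ref{main2} are Propositions~\ref{prop:unirat}
and~\ref{prop:D}. The ``if'' part of~\ref{main3} is~\eqref{eq:sign}.

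For the converse, regard the surface $T$ of~\eqref{eq:T} as an irreducible
variety over $\overline\QQ$, and let $\Lambda$ be an algebraic closure of its
function field. The tautological data define threefolds $X_k^{\mathrm{gen}}$ over
$\Lambda$. Consider data $(E,\tau,\varepsilon,a)$ over any algebraically closed
field such that $j(E)$ and $a$ are algebraically independent over $\QQ$. The
corresponding point of $T$ lies over the generic point. So all the threefolds
$X_k$ attached to these data are obtained from the $X_k^{\mathrm{gen}}$ by base
change along one $\overline\QQ$-embedding of $\Lambda$. This applies both to the
complex data in~\ref{main3} and to the data of Theorem~\ref{thm:Omega}.

Stable birationality is not affected by an extension of algebraically closed
fields. So if the complex threefolds $X_k$ and $X_l$ are stably birational, then
the same is true over $\Lambda$, and hence over $\Omega$. By
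Theorem~\ref{thm:Omega}, we get $k\equiv\pm l\bmod m$.
\end{proof}

We finish by showing that zero-cycles do not distinguish our threefolds.

\begin{proposition}
\label{prop:CH}
For any complex data as in~\ref{setup:X} and any field $K\supset\CC$ we have
$\CH_0((X_k)_K)\simeq\CH_0((X_1)_K)$.
\end{proposition}

\begin{proof}
Both threefolds have rational points, so it is enough to compare the subgroups of
cycles of degree zero. By Proposition~\ref{prop:unirat} these subgroups are
killed by $2$.

Take $k$ positive and odd. Multiplication by $k$ on $E$ takes the first action of
$G$ to the $k$-th one. It induces a rational map $X_1\dashrightarrow X_k$ over
$\Sigma$. Let $U\subset\Sigma$ be the open set over which $\hat R\to\Sigma$ is
\'etale. Over $U$ our map is a finite \'etale morphism of degree $k^2$. Resolve
it, without changes over $U$, to a morphism $g:\tilde X\to X_k$ from a smooth
projective threefold. Then $\CH_0(\tilde X_K)=\CH_0((X_1)_K)$ and $g_*g^*=k^2$.

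We claim that $g^*g_*=k^2$ on zero-cycles as well. By the moving lemma it is
enough to check this for a closed point $P$ lying over $U$. Passing to its
residue field and pushing forward, we may assume that $P$ is rational. Then
$g^*g_*P$ is a divisor on the fiber through $P$, which is a smooth curve of genus
one. Over $\overline K$ this divisor is $\sum_{e\in E[k]}(P+e)$. The sum of all
points of $E[k]$ is zero, so the divisor is linearly equivalent to $k^2P$ over
$\overline K$, and hence over $K$. This proves the claim. Since $k^2$ is odd,
$g_*$ and $g^*$ are mutually inverse on cycles of degree zero.
\end{proof}

\begin{remark}
Under the assumption of Theorem~\ref{thm:main}\ref{main3}, each point
$(E,k\tau,\varepsilon,a)$ lies over the generic point of $T$. Hence the
threefolds $X_k$ are conjugate under automorphisms of $\CC$. If one of them were
stably rational, then all of them would be, contrary to the theorem. So none of
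them is stably rational, and our examples do not decide whether rationality or
stable rationality is a derived invariant of complex threefolds.
\end{remark}

\end{document}
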